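\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H^{d-1}_\infty}
\newcommand{\ball}{\mathrm B}
\newcommand{\eK}{\mathbf e_K}
\newcommand{\eps}{\varepsilon}
\newcommand{\sa}{\mathsf a}
\newcommand{\bb}{\mathsf b}
\newcommand{\BB}{\mathsf B}
\DeclareMathOperator{\Bcap}{Bcap}
\DeclareMathOperator{\BScap}{BScap}
\DeclareMathOperator{\Rcap}{Cap}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

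\title{The dimension of branching harmonic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The branching capacity of a finite set $K\subset\Z^d$, $d\ge5$, is the mass of an equilibrium measure, which describes where a critical branching random walk coming from afar first meets $K$. We prove that this measure concentrates on $O(\Bcap(K)^{(d-1)/(d-4)})$ points, hence on $O(\operatorname{diam}(K)^{d-1})$ points, whatever the shape of $K$. Likewise, for every $d\ge 2$, the Brownian snake first meets an arbitrary compact set in a fixed set of $\sigma$-finite $(d-1)$-dimensional measure. The exponent $d-1$ is optimal, and it drops strictly on uniformly rough sets. Thus \O ksendal's conjecture, which fails for Brownian motion when $d\ge3$, holds in all dimensions under critical branching. The proofs rest on an explicit sum-of-squares identity.
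\end{abstract}

\maketitle

\section{Introduction}

Consider a Galton--Watson plane tree with offspring law $\mu$, and a probability $\theta$ on $\Z^d$. Place the root at $x$, and displace each child from its parent by an independent step of law $\theta$. We write $\PP_x$ for the law of this branching random walk (BRW), and $\mathscr R_c$ for the set of sites that it visits. On the lattice we always take $d\ge5$ and assume that
\begin{align}
&\text{$\mu$ has mean $1$, variance $\sigma^2>0$ and a finite third moment,}\label{hyp-tree}\\
&\text{$\theta$ is symmetric, irreducible and finitely supported.}\label{hyp-step}
\end{align}

Let $g$ be the Green function of the $\theta$-random walk, and let $K\subset\Z^d$ be finite and nonempty. Zhu \cite[Theorem 1.1]{Zhu} proved that the branching capacity
\begin{equation}\label{def-bcap}
\Bcap(K):=\lim_{x\to\infty}\frac{\PP_x(\mathscr R_c\cap K\ne\emptyset)}{g(x)}
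\end{equation}
exists and equals $\sum_{a\in K}\eK(a)$, where $\eK(a)$ is an escape probability, recalled in Section~\ref{s:pre}. He also proved that, given that the BRW meets $K$, the first point of $K$ visited in depth-first order converges in law, as $x\to\infty$, to
\[
\omega_K(a):=\eK(a)/\Bcap(K),\qquad a\in K.
\]
We call $\omega_K$ the \emph{branching harmonic measure}. Our first result bounds how widely it can spread.

\begin{theorem}\label{t:lattice}
Let $d\ge5$ and assume \eqref{hyp-tree} and \eqref{hyp-step}. There exist $\eps\in(0,1)$ and $C<\infty$, depending only on $(d,\mu,\theta)$, such that for every finite nonempty $K\subset\Z^d$,
\[
\sum_{a\in K}\eK(a)^{1-\eps}\le C\,\Bcap(K)^{1+\frac{3\eps}{d-4}}.
\]
\end{theorem}

\begin{corollary}\label{c:lattice}
Let $N_K:=\Bcap(K)^{(d-1)/(d-4)}$. For every $t\ge1$ there is $A\subset K$ with
\[
\#A\le t\,N_K\qquad\text{and}\qquad\omega_K(A)\ge1-Ct^{-\eps}.
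\]
Moreover,
\[
\log\Bcap(K)\le\sum_{a\in K}\omega_K(a)\log\frac1{\omega_K(a)}\le\frac{d-1}{d-4}\log\Bcap(K)+C.
\]
\end{corollary}

If $K$ has diameter $r\ge1$, then $N_K\le Cr^{d-1}$ by \cite[Theorem 1.4]{Zhu}. So the BRW sees no more points of $K$ than there are on a sphere of the same diameter. The exponents are attained by cubes, see Remark~\ref{r:sharp}.

Bai, Delmas and Hu \cite{BDH} identified the scaling limit of $\Bcap$ as a capacity $\BScap$ attached to the Brownian snake. We now turn to that setting, where any $d\ge2$ is allowed. Let $\NN_x$ be the excursion measure of the snake $(W_s)$ from $x\in\R^d$, and let $\widehat W_s$ be the tip of $W_s$, see \cite{LG99}. For a compact set $K\not\ni x$ put $\tau_K:=\inf\{s:\widehat W_s\in K\}$. When $\NN_x(\tau_K<\infty)>0$, we define
\[
\omega_K^x(A):=\NN_x\big(\widehat W_{\tau_K}\in A\,\big|\,\tau_K<\infty\big).
\]

\begin{theorem}\label{t:snake}
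Let $d\ge2$. For every compact $K\subset\R^d$ and every $x\notin K$ with $\NN_x(\tau_K<\infty)>0$,
\[
\limsup_{r\to0}\frac{\omega_K^x(\ball(\xi,r))}{r^{d-1}}>0\qquad\text{for $\omega_K^x$-almost every $\xi$.}
\]
Consequently, $\omega_K^x$ is carried by a Borel set of $\sigma$-finite $(d-1)$-dimensional Hausdorff measure.
\end{theorem}

No regularity of $K$ is required. For a sphere centered at $x$ the measure $\omega_K^x$ is uniform, so $d-1$ cannot be lowered.

Let $\HH$ denote the $(d-1)$-dimensional Hausdorff content. We call $K$ \emph{uniformly rough} if there is $c_0>0$ such that, for all $z\in K$ and $r\le c_0$,
\begin{enumerate}
\item[(R1)] $\HH(K\cap\ball(z,r))\ge c_0r^{d-1}$;
\item[(R2)] every hyperplane through $z$ contains a point of $\ball(z,r)$ at distance at least $c_0r$ from $K$.
\end{enumerate}
The von Koch curve and its products with cubes are examples.

\begin{theorem}\label{t:drop}
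If in addition $K$ is uniformly rough, then $\omega_K^x$ is carried by a set of packing dimension, and hence of Hausdorff dimension, strictly less than $d-1$.
\end{theorem}

For classical harmonic measure, the bound $d-1$ was conjectured by \O ksendal \cite{Oks}. In the plane, Makarov \cite{Mak} showed that the dimension equals $1$ for every simply connected domain. Jones and Wolff \cite{JW} showed that it is at most $1$ for every domain, and Wolff \cite{W93} obtained a carrier of $\sigma$-finite length. For $d\ge3$, Bourgain \cite{Bou} bounded the dimension away from $d$, but the conjecture is false \cite{W95,LVV}. The optimal bound is unknown; Colbrook and Sadeghi \cite{CS} recently obtained $d-1+e^{-2}$ for $d\ge4$. Lattice versions of the theorems of Makarov and Bourgain appear in \cite{Law} and \cite{BM}. Theorems~\ref{t:lattice} and~\ref{t:snake} settle the same problem for critical branching, and Theorem~\ref{t:drop} shows that Makarov's equality does not carry over.

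Earlier work in the branching case compares hitting probabilities with the Riesz capacity $\Rcap_{d-4}$, see Dhersin and Le Gall \cite{DLG} and Asselah, Schapira and Sousi \cite{ASS}. This shows that $\omega_K^x$ charges no set of dimension less than $d-4$. We know of no published upper bound. The Riesz theory does not describe the measures themselves: Remark~\ref{r:riesz} shows that $\BScap$ is not a multiple of $\Rcap_{d-4}$, which answers a question raised in \cite{BDH}.

The idea of the proofs is as follows. By Le Gall \cite{LG94} and Zhu \cite{Zhu}, branching harmonic measure is the harmonic measure of the operator $\Delta-6u$, where $u$ is a multiple of the hitting probability and solves $\Delta u=6u^2$. Let $h$ be its Green function. For a half-space the model is $u=x_1^{-2}$, $h=x_1^3$, and $k=hu^{3/2}$ is proportional to the density of the measure. Bounding such a density from below by an integration by parts is the strategy of Jones and Wolff. In that work, and in its extension to $p$-harmonic measure with $p\ge d$ \cite{ALV}, the logarithm of the gradient satisfies a differential inequality. Here we build instead a vector field from $u$, $h$ and the Fisher information $|\nabla h|^2/h$, whose divergence is a sum of squares. Bochner's formula for the Fisher information is classical \cite{BE}, and the search for squares modulo divergences is in the spirit of \cite{JM}. Our identity does not involve the dimension, which is why it transfers to the lattice.

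Section~\ref{s:div} contains the identity. Section~\ref{s:snake} deduces Theorems~\ref{t:snake} and~\ref{t:drop}, and Section~\ref{s:lattice} proves Theorem~\ref{t:lattice} and its corollary. Assumptions \eqref{hyp-tree} and \eqref{hyp-step} are stronger than those of \cite{BDH}; we do not treat unbounded steps.

Balls $\ball(x,r)$ are closed. Constants $c,C>0$ may change from line to line. We write $f\lesssim f'$ for $f\le Cf'$, and $f\asymp f'$ when also $f'\lesssim f$.

\section{A divergence inequality}\label{s:div}

\subsection{An algebraic lemma}
Let $p,v$ be vectors of a finite-dimensional Euclidean space, and let $H$ be a linear map of that space, with Hilbert--Schmidt norm $|H|$. Put
\[
s:=|v|^2,\qquad j:=v+2p,\qquad q:=v-3p,\qquad N:=1+|H|^2+s^2+(1+s)|p|^2 .
\]
Given a smooth function $\gamma$ on $[0,\infty)$ and $\eps>0$, define
\begin{align}
T&:=\tfrac59|H|^2+2\gamma'(s)\,(Hv+sp)\cdot j+5-\tfrac{22}3\,p\cdot v+\tfrac23s+6|p|^2,\label{def-T}\\
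\zeta&:=\tfrac5{12}(v-2p)+\tfrac5{18}(2Hv+sv)+\gamma(s)j,\notag\\
R&:=T-\eps\,q\cdot\zeta,\qquad \Gamma:=p\cdot(j+\eps\zeta).\notag
\end{align}
If $\gamma'$ is bounded, Young's inequality gives
\begin{equation}\label{crude}
(|p|+|v|)\big(|H||v|+(1+s)(|p|+|v|)\big)\lesssim N,\quad\text{so}\quad(|p|+|v|)(|j|+|\zeta|)\lesssim N.
\end{equation}

\begin{lemma}\label{l:alg}
Let $A_0\ge1$. There exist a smooth $\gamma$, with $\gamma'$ and $(1+s)^2\gamma''$ bounded, and constants $\eps_0\in(0,\frac12)$ and $C$, all depending only on $A_0$, with the following property. If $s\le A_0(1+|H|)$ and $\eps\le\eps_0$, then
\begin{gather}
(|p|-1)^2\le CT,\qquad N\le C(1+T),\label{alg1}\\
R\ge T/2,\qquad 3-CT\le\Gamma\le C(1+T).\label{alg2}
\end{gather}
\end{lemma}

\begin{proof}
Let $T_0$ be the quantity \eqref{def-T} for $\gamma_0(s):=2\log\frac{9+s}{18}-\frac7{12}$. With
\[
t:=\frac{4s}{9+s}\in[0,4),\qquad D:=30+6t+t^2,
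\]
we claim that
\begin{equation}\label{sos}
T_0=\frac59\Big|H+\frac{18\,j\otimes v}{5(9+s)}\Big|^2+\frac D{20}\Big|j-\frac{5(40+3t)}{3D}\,v\Big|^2+\frac{5(120+29t)}{36D}\,\frac{(s-9)^2}{s+9}.
\end{equation}
Indeed, substitute $p=(j-v)/2$ and complete the square in $H$. The remaining terms are
\[
\frac D{20}|j|^2-\frac{40+3t}6\,j\cdot v+\frac{35}6s+5 .
\]
Now complete the square in $j$, and use
\[
2(19t+8)D-t(40+3t)^2=(t-2)^2(29t+120).
\]
This gives \eqref{sos}.

The last term of \eqref{sos} yields $\big||v|-3\big|\lesssim\sqrt{T_0}$. The coefficient of $v$ in the second square equals $\frac53$ at $t=2$, and $|t-2||v|\lesssim\big||v|-3\big|$. Since $j-\frac53v=-\frac23q$, we obtain
\begin{equation}\label{dev}
(|v|-3)^2+|q|^2+(|p|-1)^2\lesssim T_0 .
\end{equation}
The first square now gives $|H|\lesssim1+\sqrt{T_0}$, and the hypothesis gives $s\lesssim1+\sqrt{T_0}$. In particular $|H|^2+s^2\lesssim T_0$ when $s\ge16$.

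Take a smooth $\gamma_1$ that vanishes on $[0,16]$, with $0\le\gamma_1'\le1$ and $\gamma_1'=1$ on $[17,\infty)$. Set $\gamma:=\gamma_0+c_*\gamma_1$. We have
\[
(Hv+sp)\cdot j\ge s|p|^2-C(|H|^2+s^2),
\]
so $T\ge\frac12T_0+2c_*\gamma_1'(s)\,s|p|^2$ if $c_*>0$ is small. This proves \eqref{alg1}.

Next we show that $|q||\zeta|\lesssim T$. When $T$ is bounded away from zero, this follows from \eqref{crude} and \eqref{alg1}. When $T$ is small, \eqref{sos} and \eqref{dev} show that $(p,v,H)$ is within $C\sqrt T$ of $(e,3e,-3e\otimes e)$, where $e=v/|v|$. At that point $\zeta=(\frac{35}{12}+5\gamma(9))e=0$. Hence $|\zeta|\lesssim\sqrt T$, and the bound follows from \eqref{dev}. Thus $R\ge T/2$ for small $\eps$.

Finally, $p\cdot j=5|p|^2+p\cdot q\ge4-CT$ by \eqref{dev}, while $|p|(|j|+|\zeta|)\lesssim1+T$. This gives the bounds on $\Gamma$.
\end{proof}

\subsection{The divergence identity}
Let $u,h$ be positive functions on an open subset of $\R^d$ such that
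\[
\Delta u=6u^2,\qquad\Delta h=6uh .
\]
We set
\[
w:=u^{-1/2},\quad k:=hw^{-3},\quad p:=\nabla w,\quad v:=w\nabla\log h,\quad H:=w^2\nabla^2\log h .
\]
Then $\operatorname{tr}H=6-s$, so Lemma~\ref{l:alg} applies with $A_0$ depending only on $d$. Let $\varphi>0$ be continuous and piecewise $C^1$, and define $\kappa$ by $w\varphi'(w)=\eps\kappa(w)\varphi(w)$. Put
\begin{equation}\label{JQL}
J:=u\nabla h-h\nabla u,\qquad Q:=\frac5{12}uh+\frac5{18}\frac{|\nabla h|^2}h,\qquad\Lambda:=k^{-\eps}\varphi(w).
\end{equation}

\begin{proposition}\label{p:div}
The field $Y:=\Lambda\big(J+\eps\nabla Q+\eps\gamma(s)J\big)$ satisfies
\[
Y=\Lambda k\,(j+\eps\zeta),\qquad\dv Y=\eps\,\Lambda hu^2\,\big(R+\kappa(w)\Gamma\big)\quad\text{a.e.}
\]
\end{proposition}

\begin{proof}
We have $J=kj$ and $\dv J=0$. Differentiation gives
\begin{gather*}
\nabla(uh)=k(v-2p),\qquad\nabla\frac{|\nabla h|^2}h=k(2Hv+sv),\\
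\nabla s=\frac2w(Hv+sp),\qquad\nabla\Lambda=\frac{\eps\Lambda}w(\kappa p-q).
\end{gather*}
If $\Delta h=Vh$, Bochner's formula reads
\[
\Delta\frac{|\nabla h|^2}h=h\big(2|\nabla^2\log h|^2+2\nabla V\cdot\nabla\log h+V|\nabla\log h|^2\big).
\]
With $V=6u$ we obtain
\begin{equation}\label{lap}
\Delta(uh)=hu^2(12-4p\cdot v),\qquad\Delta\frac{|\nabla h|^2}h=hu^2\big(2|H|^2-24p\cdot v+6s\big).
\end{equation}
Since $k/w=hu^2$ and $-q\cdot j=6|p|^2+p\cdot v-s$, it follows that
\[
\Delta Q+J\cdot\nabla\gamma(s)=hu^2\,(T+q\cdot j).
\]
Multiply by $\eps\Lambda$ and add $\nabla\Lambda\cdot k(j+\eps\zeta)$.
\end{proof}

\section{Hitting points of the Brownian snake: Proof of Theorems \ref{t:snake} and \ref{t:drop}}\label{s:snake}

\subsection{Preliminaries}
Fix $K$ and $x$ as in Theorem~\ref{t:snake}, and take $\eps=\eps_0$. Let $\Omega$ be the component of $K^c$ containing $x$, and let $\delta(y):=d(y,K)$. For a compact set $F$ put $u_F(y):=\frac23\NN_y(\tau_F<\infty)$. By \cite[Chapters V and VI]{LG99}, $u_F$ is the maximal nonnegative solution of $\Delta u=6u^2$ in $F^c$, and
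\begin{equation}\label{KO}
u_F(y)\lesssim d(y,F)^{-2}.
\end{equation}
The function $u_K$ is positive on $\Omega$, and we write $w_K:=u_K^{-1/2}$.

Choose a decreasing sequence of smoothly bounded compact neighborhoods $K_n\subset\{\delta\le1/n\}$ of $K$. We have $\tau_{K_n}\uparrow\tau_K$, by continuity of $\widehat W$. Hence $\omega_n:=\omega^x_{K_n}$ converges weakly to $\omega_K^x$, and $u_{K_n}\downarrow u_K$. By interior estimates, the latter convergence holds in $C^2_{\rm loc}(\Omega)$.

From now on $n$ is large, $u:=u_{K_n}$, and $\Omega_n$ is the component of $K_n^c$ containing $x$. Let $G$ be the minimal Green function of $\Delta-6u$ in $\Omega_n$, and let $h:=G(x,\cdot)$, extended by zero. We keep the notation of Section~\ref{s:div}. Unless stated otherwise, constants may depend on $(d,K,x)$ but not on $n$. We have
\begin{equation}\label{green}
G(y,y')\le C_M\,\rho^{2-d}\qquad\text{if }|y-y'|\ge\rho\text{ and }\delta(y')\le M\rho .
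\end{equation}
For $d\ge3$, compare with the Newtonian kernel. For $d=2$, let $z\in K$ be closest to $y'$. Then $u\ge u_{\{z\}}=\frac23|\cdot-z|^{-2}$, and we compare with the scale-invariant operator $\Delta-4|\cdot-z|^{-2}$.

Le Gall \cite[Section 2]{LG94} proved that, under $\NN_y(\cdot\,|\,\tau_{K_n}<\infty)$, the path $W_{\tau_{K_n}}$ is the diffusion with generator $\frac12\Delta+\nabla\log u\cdot\nabla$, stopped on reaching $K_n$. We double its speed and call it $X$, with law $\PP_y$, lifetime $\tau$ and endpoint $\xi$. Its generator is
\[
\LL f=\Delta f-\frac4w\,p\cdot\nabla f=\frac1u(\Delta-6u)(uf).
\]
So under $\PP_x$ the point $\xi$ has law $\omega_n$, and $X$ has occupation density $hu/u(x)$.

The equation for $u$ reads $w\Delta w=3(|p|^2-1)$. It gives
\begin{equation}\label{Lw}
\LL w=-\frac{3+|p|^2}w,\qquad\LL(w^2)=-6 .
\end{equation}
Therefore $\EE_y\tau\le w(y)^2/6$ and $\EE_y\int_0^\tau(|p|/w)(X_t)\,dt\le w(y)$. Bounding separately the martingale part and the drift of $X$, we get
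\begin{equation}\label{disp}
\EE_y|\xi-y|\lesssim w(y).
\end{equation}

\subsection{Two local estimates}

\begin{lemma}\label{l:local}
There is $L=L(d)$ such that, for all $z\in K$ and $\rho\le\delta(x)/4$,
\begin{align}
u&\gtrsim\rho^{-d-1}\,\HH(K\cap\ball(z,\rho))\qquad\text{on }\Omega_n\cap\ball(z,2\rho),\label{loc1}\\
\omega_n(\ball(z,L\rho))&\gtrsim\rho^{-3}\,\HH(K\cap\ball(z,\rho))\,\sup_{\ball(z,\rho)}h .\label{loc2}
\end{align}
\end{lemma}

\begin{proof}
Let $F:=K\cap\ball(z,\rho)$. The function $\phi(y):=u(y)\PP_y(\xi\in\ball(z,L\rho))$ solves $\Delta\phi=6u\phi$ in $\Omega_n$. By \eqref{disp}, we can choose $L$ so that $\phi\ge\frac12\rho^{-2}$ on $\Omega_n\cap\ball(z,3\rho)\cap\{w\le\rho\}$.

Start a Brownian motion with generator $\Delta$ at $y\in\Omega_n\cap\ball(z,2\rho)$. It must enter $\{w\le\rho\}$ before it reaches $K_n$, and until then $6u\le6\rho^{-2}$. The Feynman--Kac formula gives $\phi(y)\ge\frac12\rho^{-2}\pi(y)$. Here $\pi(y)$ is the probability of hitting $F$ for the motion killed at rate $6\rho^{-2}$ and on leaving $\ball(z,3\rho)$.

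By Frostman's lemma, $F$ carries a measure $\nu$ with $\nu(F)\gtrsim\HH(F)$ and $\nu(\ball(\cdot,r))\le r^{d-1}$ for all $r$. Its potential for the killed motion is at most $C\rho$ everywhere, and at least $c\rho^{2-d}\nu(F)$ on $\ball(z,2\rho)$. Hence $\pi(y)\gtrsim\rho^{1-d}\HH(F)$, and
\[
\phi\gtrsim\rho^{-d-1}\HH(F)\qquad\text{on }\Omega_n\cap\ball(z,2\rho).
\]
Since $\phi\le u$, this proves \eqref{loc1}.

For $y\in\Omega_n\cap\ball(z,\rho)$, we have $G(\cdot,y)\lesssim\rho^{2-d}$ on $\partial\ball(z,2\rho)$ by \eqref{green}. The maximum principle outside $\ball(z,2\rho)$ then gives $\rho^{-d-1}\HH(F)\,G(x,y)\lesssim\rho^{2-d}\phi(x)$, which is \eqref{loc2}.
\end{proof}

\begin{lemma}\label{l:rough}
Let $K$ be uniformly rough. There is $\delta_1>0$ such that, for all $y\in\Omega$ with $\delta(y)\le\delta_1$,
\[
w_K(y)\asymp\delta(y),\qquad\int_{\ball(y,\delta(y)/2)}(|\nabla w_K|-1)^2\gtrsim\delta(y)^d .
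\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{KO}, \eqref{loc1} and (R1), on letting $n\to\infty$.

Suppose that the second fails along points $y_i$ with $\delta(y_i)\to0$. Center at $y_i$ and dilate by $1/\delta(y_i)$. Along a subsequence, the sets converge locally in the Hausdorff sense to a closed set $K^*$. On the component $\Omega^*$ of its complement containing $0$, the rescaled functions $w_K$ converge in $C^2_{\rm loc}$ to a function $w^*$ with
\[
w^*\asymp d(\cdot,K^*),\qquad w^*\Delta w^*=3(|\nabla w^*|^2-1).
\]
On $\ball(0,\frac12)$ we have $|\nabla w^*|=1$. There $w^*$ is harmonic, and it is affine because $2|\nabla^2w^*|^2=\Delta|\nabla w^*|^2=0$. By analyticity, $w^*$ is affine on $\Omega^*$. As it vanishes on $\partial\Omega^*$, the domain $\Omega^*$ is a half-space. So $K^*$ contains a hyperplane, which contradicts (R2).
\end{proof}

\subsection{A weighted estimate}

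\begin{proposition}\label{p:weight}
There is $\beta\in[0,1)$, which can be taken positive if $K$ is uniformly rough, such that for all small $\lambda>0$ and all $n\ge n_0(\lambda)$,
\[
\int_{\Omega_n\cap\{\lambda\le w<2\lambda\}}k^{-\eps}(1+|p|^2)\,hu^2\,dy\lesssim\lambda^{\eps\beta}.
\]
\end{proposition}

\begin{proof}
By \eqref{alg2}, there is $\kappa_0\in(0,1)$ such that, for $0\le\beta\le\kappa_0$,
\[
R+\kappa_0\Gamma\ge T/4+3\kappa_0,\qquad R-\beta\Gamma\ge T/4-C\beta .
\]
We apply Proposition~\ref{p:div} with
\[
\varphi(w)=w^{-\eps\beta}\quad(w\ge2\lambda),\qquad\varphi(w)=(2\lambda)^{-\eps\beta}\Big(\frac w{2\lambda}\Big)^{\eps\kappa_0}\quad(w\le2\lambda).
\]
Fix $\chi\in C_c^\infty(\R^d\setminus\{x\})$, with values in $[0,1]$, equal to $1$ near $K$.

We first check that $Y$ vanishes on $\partial\Omega_n$; in this paragraph, constants may depend on $n$ and $\lambda$. Let $\delta_n:=d(\cdot,K_n)$. Since the boundary is smooth, $u\sim\delta_n^{-2}$ near it \cite{BMa}. Harnack's inequality and Schauder estimates show that $p$, $v$ and $H$ are bounded there. For $\eta\in(0,1)$, the function $\delta_n^{3-\eta}$ is a supersolution of $\Delta-6u$ near the boundary, so $h\lesssim\delta_n^{3-\eta}$. Thus $|Y|\lesssim k^{1-\eps}\varphi(w)\lesssim\delta_n^{\eps\kappa_0-\eta}$, which tends to $0$ if $\eta<\eps\kappa_0$.

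The set $\Omega\cap\supp\nabla\chi$ is a fixed compact subset of $\Omega\setminus\{x\}$. On it $u\asymp1$ and $h\lesssim1$, by \eqref{green}, so interior estimates give $|Y|\lesssim1$. The divergence theorem now yields $\int\chi\dv Y=-\int Y\cdot\nabla\chi\lesssim1$. In terms of the measure $dm:=\chi\Lambda hu^2\,dy$ on $\Omega_n$, this gives
\begin{equation}\label{mineq}
\tfrac14\int T\,dm+3\kappa_0\,m(w<2\lambda)\le C+C\beta\,m(w\ge2\lambda).
\end{equation}
For a general $K$ we take $\beta=0$.

Suppose that $K$ is uniformly rough. Decrease $\delta_1$ so that $\chi=1$ on $\{\delta\le2\delta_1\}$. We have $m(\delta>\delta_1)\lesssim1$. If $w(y)\ge2\lambda$ and $\delta(y)\le\delta_1$, then $\delta(y)\gtrsim\lambda$, because $w\le w_K$. For $n\ge n_0(\lambda)$, the second estimate of Lemma~\ref{l:rough} therefore holds with $w$ in place of $w_K$ at all such points. By Harnack's inequality, the density of $m$ varies by a bounded factor on $\ball(y,\delta(y)/2)$. So \eqref{alg1} and the Besicovitch covering theorem give
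\[
m(w\ge2\lambda)\lesssim1+\int T\,dm,
\]
uniformly in $\beta\le\kappa_0$. For small $\beta>0$, the last term of \eqref{mineq} can then be absorbed.

In both cases $\int_{\{w<2\lambda\}}(1+T)\,dm\lesssim1$. On $\{\lambda\le w<2\lambda\}$ we have $\chi=1$ by \eqref{KO}, and $\varphi(w)\asymp\lambda^{-\eps\beta}$. We conclude with \eqref{alg1}.
\end{proof}

\subsection{Proof of Theorems \ref{t:snake} and \ref{t:drop}}
Let $r>0$ be small, $\vartheta\in(0,\frac12)$, $\lambda:=\vartheta r$, and let $n$ be large in terms of these. We first show that
\begin{equation}\label{path}
\PP_x\Big(\sup_{\ball(\xi,r)}h<\vartheta^4r^{3-\beta}\Big)\lesssim\vartheta^{\eps/2}.
\end{equation}
Consider the additive functional
\[
A_t:=\int_0^t\big((1+|p|^2)\,u\,\mathbf 1_{\{\lambda\le w<2\lambda\}}\big)(X_{t'})\,dt' .
\]
Take a smooth $\psi\ge0$, equal to $1$ on $[0,\lambda]$ and to $0$ on $[2\lambda,\infty)$, with $\lambda|\psi'|+\lambda^2|\psi''|\lesssim1$. By \eqref{Lw}, we have $|\LL\psi(w)|(X_t)\,dt\lesssim dA_t$. The process $\psi(w(X_t))$ starts at $0$ and ends at $1$. Dynkin's formula, applied when $A$ first exceeds $\eta$ or at time $\tau$ if it never does, gives
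\[
\PP_x(A_\tau\le\eta)\lesssim\eta .
\]
On the other hand, Proposition~\ref{p:weight} and the occupation formula give
\[
\EE_x\int_0^\tau k(X_t)^{-\eps}\,dA_t\lesssim\lambda^{\eps\beta}.
\]

Let $S$ be the first time at which $w(X)\le2\lambda$ and $h(X)\ge\vartheta\lambda^{3-\beta}$. If there is no such time, the last integral is at least $\vartheta^{-\eps}\lambda^{\eps\beta}A_\tau$. Choosing $\eta=\vartheta^{\eps/2}$, we obtain $\PP_x(S=\infty)\lesssim\vartheta^{\eps/2}$. By \eqref{disp} and the Markov property, $\PP_x(S<\infty,\,|\xi-X_S|>r)\lesssim\vartheta$. This proves \eqref{path}.

Let $(z_i)$ be a maximal $r$-separated subset of $K$. For large $n$, the balls $\ball(z_i,2r)$ cover $K_n$. Let $I$ be the set of indices $i$ with $\sup_{\ball(z_i,3r)}h\ge\vartheta^4r^{3-\beta}$. By \eqref{path}, the closed set $\bigcup_{i\in I}\ball(z_i,2r)$ has $\omega_n$-measure at least $1-C\vartheta^{\eps/2}$. We also sum \eqref{loc2} over $I$ with $\rho=3r$; the balls $\ball(z_i,3Lr)$ have bounded overlap. Along a subsequence, $I$ does not depend on $n$. Letting $n\to\infty$, we find that $F_{r,\vartheta}:=K\cap\bigcup_{i\in I}\ball(z_i,2r)$ satisfies
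\begin{equation}\label{cover}
\omega_K^x(F_{r,\vartheta})\ge1-C\vartheta^{\eps/2},\qquad\sum_{i\in I}\HH(K\cap\ball(z_i,2r))\lesssim\vartheta^{-4}r^\beta .
\end{equation}

{\bf Proof of Theorem \ref{t:snake}.} Let $E$ be a Borel set on which $\rho^{1-d}\omega_K^x(\ball(\cdot,\rho))\to0$ uniformly as $\rho\to0$. The second bound in \eqref{cover} shows that $\omega_K^x(E\cap F_{r,\vartheta})\to0$ as $r\to0$. The first bound then gives $\omega_K^x(E)\lesssim\vartheta^{\eps/2}$. As $\vartheta$ is arbitrary, $E$ is a null set. By Egorov's theorem, the upper $(d-1)$-density is positive almost everywhere. The set where it is positive has $\sigma$-finite $(d-1)$-dimensional measure, by \cite[Theorem 6.9]{Mat}. \qed

\medskip
{\bf Proof of Theorem \ref{t:drop}.} Take $r=2^{-l}$ and $\vartheta=r^{\beta/8}$. By (R1) and \eqref{cover}, the set $F_l:=F_{r,\vartheta}$ is covered by $Cr^{-(d-1-\beta/2)}$ balls of radius $2r$. By the Borel--Cantelli lemma, $\bigcup_{l_0}\bigcap_{l\ge l_0}F_l$ has full measure. Each intersection has upper box dimension at most $d-1-\beta/2$. \qed

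\begin{remark}\label{r:riesz}
For $d\ge5$, the capacity $\BScap(K)=\lim_{y\to\infty}|y|^{d-2}\NN_y(\tau_K<\infty)$ is not proportional to $\Rcap_{d-4}$. Let $K$ be the unit sphere of a hyperplane through $0$. The potential of its uniform measure, for the kernel $|y|^{4-d}$, is continuous. Within the hyperplane, it is strictly superharmonic inside the sphere. It is therefore larger near $0$ than on $K$. Hence $K':=K\cup\ball(0,\rho)$ has the same Riesz equilibrium measure and capacity as $K$, for small $\rho$.

However, $f:=u_{K'}-u_K$ is positive outside $K'$ and solves $\Delta f=6(u_K+u_{K'})f$, where $u_K+u_{K'}=O(|y|^{2-d})$. For large $M$, the function $|y|^{2-d}+M|y|^{6-2d}$ is a subsolution near infinity. So $f\gtrsim|y|^{2-d}$ there, and $\BScap(K')>\BScap(K)$.
\end{remark}

\section{Escape probabilities and the branching capacity: Proof of Theorem \ref{t:lattice}}\label{s:lattice}

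\subsection{Preliminaries}\label{s:pre}
In this section, constants depend only on $(d,\mu,\theta)$ unless stated otherwise. Let $P$ be the transition operator of the $\theta$-random walk $(S_i)$, and let $\Delta:=P-I$. Two sites are neighbors if their difference lies in $\supp\theta$. The gradient $\nabla f(x):=(f(x+y)-f(x))_{y\in\supp\theta}$ takes values in $\R^{\supp\theta}$, which we equip with the scalar product
\[
\sa\cdot\bb:=\tfrac12\sum_y\theta(y)\,\sa_y\bb_y .
\]
Then $\Delta(ff')=f\Delta f'+f'\Delta f+2\nabla f\cdot\nabla f'$.

Let $\mathbf p(x):=\PP_x(\mathscr R_c\cap K\ne\emptyset)$. Let $\mathbf r(x)$ be the same probability when the root has offspring law $\widetilde\mu(i):=\sum_{l>i}\mu(l)$. Both equal $1$ on $K$. Off $K$, conditioning on the first generation gives
\[
1-\mathbf r=\Psi(P\mathbf p),\qquad\mathbf p=(1-\mathbf r)P\mathbf p,\qquad\text{where }\Psi(t):=\sum_{i\ge0}\widetilde\mu(i)(1-t)^i .
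\]
The escape probability is
\[
\eK(x)=\EE_x\prod_{i\ge1}(1-\mathbf r(S_i)),
\]
and it tends to $1$ at infinity; see \cite{Zhu} or \cite[Section 4]{BDH}. We put
\[
u:=\frac{\sigma^2}{12}\,\mathbf p,\qquad h:=(1-\mathbf r)\eK,\qquad V:=\frac{\mathbf r}{1-\mathbf r}\ \text{ on }K^c .
\]
Thus $h=0$ on $K$, $\eK=Ph$, and
\begin{equation}\label{deq}
\Delta u=Vu,\qquad\Delta h=Vh\qquad\text{on }K^c .
\end{equation}
By \eqref{hyp-tree}, $\Psi$ is positive and $C^2$ on $[0,1]$, with $\Psi(0)=1$ and $\Psi'(0)=-\sigma^2/2$. Hence $0\le V\lesssim u$. Where $u$ is small, $V$ is a fixed $C^2$ function of $u$, so
\begin{equation}\label{V}
V=6u\,(1+O(u)),\qquad\nabla_yV=6\nabla_yu\,(1+O(u)).
\end{equation}

The set $\Omega:=\{h>0\}$ is the infinite component of $K^c$. The values of $u$ at neighboring sites are comparable, and so are those of $h$ at neighboring sites of $\Omega$. With $\delta:=d(\cdot,K)$, we have
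\begin{equation}\label{udelta}
\delta^{2-d}\lesssim u\lesssim\delta^{-1}\qquad\text{on }K^c .
\end{equation}
The lower bound is \eqref{def-bcap} for a single point. The upper bound is Kolmogorov's survival estimate, since the tree needs $c\delta$ generations to reach $K$.

We also record the behavior at infinity, where constants may depend on $K$. We have $\Delta u=O(|x|^{4-2d})$ and $\Delta h=O(|x|^{2-d})$. So $u=g*(-\Delta u)$ and $1-h=g*\Delta h$. Since $|\nabla g|=O(|x|^{1-d})$, it follows that
\begin{equation}\label{infty}
|\nabla u|=O(|x|^{1-d}),\qquad|\nabla h|=O(|x|^{3-d}),\qquad\sum_{\Z^d}(-\Delta u)=\frac{\sigma^2}{12}\Bcap(K).
\end{equation}

As before, $w:=u^{-1/2}$ and $k:=hw^{-3}$. We set $\alpha:=\frac1{3(d-2)}$ and $\eta:=w^{-2\alpha}$.

\begin{lemma}\label{l:grad}
On $\Omega$ we have $|\nabla u|/u+|\nabla h|/h\lesssim\eta$.
\end{lemma}

\begin{proof}
By \eqref{udelta}, it suffices to obtain the bound $\delta^{-1/3}$ at points $x$ where $\delta=\delta(x)$ is large. Let $\bar p_n$ be the kernel of $\bar P^n$, where $\bar P:=(I+P)/2$. The Gaussian gradient and lower bounds of \cite[Theorem 5.1]{HSC} provide an integer $M$ such that
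\[
|\bar p_n(z-y)-\bar p_n(z)|\lesssim n^{-1/2}\,\bar p_{Mn}(z),\qquad z\in\Z^d,\ y\in\supp\theta .
\]
Take $n:=\lceil\delta^{2/3}\rceil$ and $f\in\{u,h\}$. On $\ball(x,\delta/2)$ we have $\bar Pf=(1+V/2)f$ with $V\lesssim1/\delta$, and the walk from $x$ cannot leave this ball in $Mn+1$ steps. So $\bar P^lf=f\,(1+O(\delta^{-1/3}))$ at $x$ and at its neighbors, for $l\le Mn$. Since $|\nabla\bar P^nf|\lesssim n^{-1/2}\bar P^{Mn}f$, the lemma follows.
\end{proof}

\begin{lemma}\label{l:far}
There is $c_1>0$ such that, for $0<t\le c_1\Bcap(K)^{-2/(d-4)}$,
\[
\sum_{\{u\le t\}}\big(u^2+t^{-1}|\nabla u|^2\big)\lesssim\Bcap(K).
\]
\end{lemma}

\begin{proof}
As $\Bcap(K)\ge\Bcap(\{0\})>0$, we may assume $t<\sigma^2/12$. Let $u_t:=u\wedge t$, so that $u_t=t$ on $K$. Summation by parts, \eqref{deq} and \eqref{infty} give
\[
\sum|\nabla u_t|^2\le\sum\nabla u\cdot\nabla u_t=t\,\Phi(t),\qquad\Phi(t):=\frac{\sigma^2}{12}\Bcap(K)+\sum_{K^c}\Big(1-\frac ut\Big)_+Vu .
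\]
The function $\Phi$ is continuous and nondecreasing, with $\Phi(0+)=\frac{\sigma^2}{12}\Bcap(K)$. The Sobolev inequality for $u_t$ gives $\#\{u\ge t\}\lesssim(\Phi(t)/t)^{d/(d-2)}$. Summing over the levels $2^{-i}t$, which is possible because $d>4$, we get
\[
\Phi(t)-\Phi(0+)\lesssim\sum_{\{u\le t\}}u^2\lesssim\Phi(t)\,\big(\Phi(t)^2\,t^{d-4}\big)^{1/(d-2)} .
\]
By continuity, $\Phi(t)\le2\Phi(0+)$ as long as $t\le c\Bcap(K)^{-2/(d-4)}$. This bounds the sum of $u^2$. For the gradient, note that $\nabla u=\nabla u_{Ct}$ on $\{u\le t\}$ for a suitable $C$.
\end{proof}

\subsection{The divergence identity on the lattice}
We define $J$, $Q$ and $\Lambda$ on $\Omega$ by \eqref{JQL}, with discrete gradients. We assume that $|\kappa(w)|\le4$ for $w\ge1$. Put
\begin{gather*}
\sa:=\frac{\nabla u}u,\qquad\bb:=\frac{\nabla h}h,\qquad\BB_z:=\nabla_z\bb,\\
p:=-\tfrac12w\,\sa,\qquad v:=w\,\bb,\qquad H_z:=w^2\BB_z .
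\end{gather*}
We view $H$ as the linear map given by $(Hv)_z=H_z\cdot v$, so that $|H|^2=\frac12\sum_z\theta(z)|H_z|^2$.

In this subsection we work at a site $x\in\Omega$ where $w$ is large. We have $J=kj$ exactly. By Lemma~\ref{l:grad},
\begin{equation}\label{small}
|\sa|+|\bb|+w^{-1}\lesssim\eta,\qquad|p|+|v|\lesssim\eta w .
\end{equation}
Since $\bb_y(x-y)=(1+\bb_{-y}(x))^{-1}-1$ and $\sum_y\theta(y)\bb_y=V$, we also have
\[
\sum_y\theta(y)\,(\BB_{-y})_y=\sum_y\theta(y)\frac{\bb_y^2}{1+\bb_y}-2V .
\]
Thus $s\le A_0(1+|H|)$ for some constant $A_0$. We take $\gamma$ and $\eps_0$ from Lemma~\ref{l:alg}, applied in $\R^{\supp\theta}$. The analogue of $\dv Y$ is
\[
\mathcal D:=J\cdot\nabla\Lambda+\eps\big[\Lambda\Delta Q+\nabla\Lambda\cdot\nabla Q+J\cdot\nabla(\Lambda\gamma(s))\big].
\]

\begin{lemma}\label{l:ddiv}
Let $\widetilde p_z:=\kappa_zp_z$, where $\kappa_z$ is the mean of $\kappa$ between $w(x)$ and $w(x+z)$ for the measure $dw/w$. Then, uniformly in $\eps\le\eps_0$,
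\[
\mathcal D=\eps\,\Lambda hu^2\,\big[R+\widetilde p\cdot(j+\eps\zeta)+O(\eta N)\big].
\]
\end{lemma}

\begin{proof}
We begin with $\Delta Q$. The product rule gives $\Delta(uh)=2uh(V+\sa\cdot\bb)$. For real numbers $b,b',h,h'$ we have
\[
h'b'^2-hb^2=2b(h'b'-hb)-b^2(h'-h)+h'(b'-b)^2 .
\]
Apply this to $\bb_y$ and $h$ at the sites $x$ and $x+z$, and average over $z$ and $y$. Since
\[
\Delta(h\bb_y)=\nabla_y(Vh)=h\big(V\bb_y+(1+\bb_y)\nabla_yV\big),
\]
we obtain the exact formula
\[
\Delta(h|\bb|^2)=h\Big[V|\bb|^2+\sum_y\theta(y)(1+\bb_y)\bb_y\nabla_yV+\sum_z\theta(z)(1+\bb_z)|\BB_z|^2\Big].
\]
By \eqref{V} and \eqref{small}, both formulas in \eqref{lap} therefore hold up to an error $O(\eta Nhu^2)$.

Next we expand the gradients:
\begin{align*}
\nabla_z\Lambda&=\frac{\eps\Lambda}w\big[\widetilde p_z-q_z+O(\eta(|p|+|v|))\big],\\
\nabla_z(uh)&=uh(\sa_z+\bb_z+\sa_z\bb_z)=k\big[v_z-2p_z+O(\eta|v|)\big],\\
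\nabla_z(h|\bb|^2)&=h\big[\bb_z|\bb|^2+(1+\bb_z)(2\BB_z\cdot\bb+|\BB_z|^2)\big]\\
&=k\big[sv_z+2(Hv)_z+O(\eta|H||v|+|H|^2/w)\big].
\end{align*}
Also $v(x+z)=w(1+\sa_z)^{-1/2}(\bb+\BB_z)$, so
\[
\nabla_zv=w^{-1}\big[H_z+p_zv+O(\eta\sqrt N)\big].
\]
The function $v\mapsto\gamma(|v|^2)$ has a bounded Hessian, and $\gamma'$ is bounded. Taylor's formula gives
\[
\nabla_z\gamma(s)=\frac1w\big[2\gamma'(s)(Hv+sp)_z+O(\eta|v|\sqrt N+N/w)\big].
\]
Finally,
\[
\nabla_z(\Lambda\gamma(s))=\gamma(s)\nabla_z\Lambda+\Lambda\,(1+O(\eta))\,\nabla_z\gamma(s).
\]

Insert these expansions into $\mathcal D$. The main terms are those of Proposition~\ref{p:div}, with $\kappa p$ replaced by $\widetilde p$. Each error term is $O(\eps\eta N\Lambda hu^2)$, by \eqref{crude} and the bounds
\[
(|p|+|v|)\,|v|\lesssim\sqrt N,\qquad(|p|+|v|)\,N/w\lesssim\eta N .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t:lattice}}
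Let $\Sigma:=\sum_{a\in K}\eK(a)^{1-\eps}$. We will choose first a large constant $w_1$, then $\eps$. Let $w_0:=C_1\Bcap(K)^{1/(d-4)}$, with $C_1$ so large that $w_0\ge4w_1$ and that Lemma~\ref{l:far} applies for $t\le4w_0^{-2}$. We take
\[
\varphi(w):=\exp(-\eps w^{-\alpha}/\alpha)\quad(w\le w_0),\qquad\varphi(w):=\varphi(w_0)\,(w_0/w)^{4\eps}\quad(w>w_0).
\]
So $\kappa(w)=w^{-\alpha}$ in the first range and $\kappa(w)=-4$ in the second.

Extend $\Lambda$ by $\eK(a)^{-\eps}$ at the sites $a\in K$ with $\eK(a)>0$, and by zero at the other sites outside $\Omega$. Extend $Q$ and $s$ by zero. The formula
\[
J_y(x)=u(x)h(x+y)-h(x)u(x+y)
\]
makes sense on all of $\Z^d$. Let $\chi$ be the indicator of $\Omega\cap\{w\ge w_1\}$, let $f:=\Lambda(1+\eps\chi\gamma(s))$, and define
\[
Y_y(x):=\frac{f(x)+f(x+y)}2\,J_y(x)+\eps\,\frac{(\chi\Lambda)(x)+(\chi\Lambda)(x+y)}2\,\nabla_yQ(x).
\]
By \eqref{deq}, the divergence $\dv Y:=\sum_y\theta(y)Y_y$ is
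\begin{equation}\label{ddiv}
\dv Y=\frac{\sigma^2}{12}\,\eK^{1-\eps}\,\mathbf 1_K+J\cdot\nabla f+\eps\big[\chi\Lambda\Delta Q+\nabla(\chi\Lambda)\cdot\nabla Q\big].
\end{equation}
The field is antisymmetric: $Y_{-y}(x+y)=-Y_y(x)$. By \eqref{infty}, $|J|+|\nabla Q|=O(|x|^{1-d})$ and $s\to0$ at infinity, while $\Lambda\to0$. Hence
\begin{equation}\label{zero}
\lim_{n\to\infty}\ \sum_{x\in[-n,n]^d}\dv Y(x)=0 .
\end{equation}

Call a site \emph{interior} if $\chi=1$ there and at all its neighbors. At such a site $\dv Y=\mathcal D$. We bound $\dv Y$ from below in three regions.

\medskip
{\bf Interior sites with $w\le w_0/2$.} Here $\kappa_z=w^{-\alpha}(1+O(\eta))$. By Lemma~\ref{l:alg}, the bracket in Lemma~\ref{l:ddiv} is at least
\[
T/2+w^{-\alpha}(3-CT)-Cw^{-2\alpha}(1+T).
\]
This is nonnegative if $w_1$ is large, uniformly in $\eps\le\eps_0$. So $\dv Y\ge0$.

\medskip
{\bf Interior sites with $w>w_0/2$.} Since $|\widetilde p|\le4|p|$, the bracket is at least
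\[
cN-C-4|p||j|-C(\eps+\eta)N .
\]
As $|j|^2\lesssim N$, it is at least $-C(1+|p|^2)$ if $w_1$ is large and $\eps$ is small. We now fix $w_1$. In this region
\[
\Lambda h\lesssim w_0^{3\eps}(w_0/w)^\eps,\qquad u^2|p|^2=\frac{|\nabla u|^2}{4u},
\]
where the first bound uses $h\le1$. Apply Lemma~\ref{l:far} to each dyadic range of $u$ and sum the geometric series. The negative parts of $\dv Y$ over this region add up to at most $C(\eps)\,w_0^{3\eps}\Bcap(K)$.

\medskip
{\bf The remaining sites.} Let $\Omega_0$ be the set of sites of $\Omega$ that are not interior. On $\Omega_0$ we have $w\asymp1$, and $\delta\lesssim1$ by \eqref{udelta}. Follow a shortest path of neighbors from $x\in\Omega_0$ to $K$. It has bounded length and ends at a site $a$ with $\eK(a)\gtrsim h(x)$. Each $a$ is reached from boundedly many sites $x$, so
\begin{equation}\label{near}
\sum_{x\in\Omega_0}h(x)^{1-\eps}\lesssim\Sigma .
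\end{equation}

The terms of \eqref{ddiv} that carry an explicit factor $\eps$, including the one inside $f$, are $O(\eps h^{1-\eps})$ on $\Omega_0$ and vanish outside $\Omega$. It remains to bound $J\cdot\nabla\Lambda$. Note that $J$ vanishes on edges with no endpoint in $\Omega$.

On an edge from $x\in\Omega_0$ to another site of $\Omega$, we have $|J_y|\lesssim h(x)$ and $|\nabla_y\Lambda|\lesssim\eps h(x)^{-\eps}$. On an edge between $x\in\Omega_0$ and $a\in K$, in either direction,
\[
J_y\nabla_y\Lambda=u(a)h(x)\big(\Lambda(x)-\eK(a)^{-\eps}\big)\ge-C\eps\,h(x)^{1-\eps},
\]
because $\Lambda(x)=e^{O(\eps)}h(x)^{-\eps}$ and $\eK(a)\gtrsim h(x)$. By \eqref{near}, the sum of $\dv Y$ over all sites that are not interior is therefore at least $(\frac{\sigma^2}{12}-C\eps)\Sigma$, where $C$ does not depend on $\eps$.

\medskip
Combining the three regions with \eqref{zero}, we obtain
\[
\Big(\frac{\sigma^2}{12}-C\eps\Big)\Sigma\le C(\eps)\,w_0^{3\eps}\,\Bcap(K).
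\]
We choose $\eps$ so small that $C\eps\le\sigma^2/24$. Since $w_0=C_1\Bcap(K)^{1/(d-4)}$, the theorem follows. \qed

\subsection{Consequences of Theorem \ref{t:lattice}}

\begin{proof}[Proof of Corollary \ref{c:lattice}]
Theorem~\ref{t:lattice} says that $\sum_a\omega_K(a)^{1-\eps}\le CN_K^\eps$. The set $A:=\{a:\omega_K(a)\ge1/(tN_K)\}$ has at most $tN_K$ points, and
\[
\omega_K(A^c)\le(tN_K)^{-\eps}\sum_a\omega_K(a)^{1-\eps}\le Ct^{-\eps}.
\]
By Jensen's inequality, the entropy is at most $\eps^{-1}\log\sum_a\omega_K(a)^{1-\eps}$. It is at least $\log\Bcap(K)$ because $\eK\le1$.
\end{proof}

\begin{remark}\label{r:sharp}
Let $\theta$ be the step law of simple random walk, and let $K=[-n,n]^d\cap\Z^d$. Then $\Bcap(K)\asymp n^{d-4}$. A boundary site $a$ of $K$ lies on the boundary of a coordinate half-space containing $K$. The probability $\widetilde u(i)$ that the BRW hits this half-space from distance $i\ge1$ is of order $i^{-2}$ \cite{LS}. The one-dimensional linear equation \eqref{deq} for the half-space has the second solution
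\[
\widetilde u(i)\sum_{0\le l<i}\frac1{\widetilde u(l)\widetilde u(l+1)}\asymp i^3 .
\]
So the walk started at $a$, killed with probability $\mathbf r$ at each later step, reaches distance $Mn$ from the half-space with probability at least $c(Mn)^{-3}$. For a large constant $M$ we have $h\ge\frac12$ there, by \cite[Proposition 4.1]{BDH}.

Hence $\eK(a)\gtrsim n^{-3}$ and $\omega_K(a)\gtrsim n^{1-d}$ at each of the $\asymp n^{d-1}$ boundary sites. The two sides in Theorem~\ref{t:lattice} are then comparable, and no set of $o(N_K)$ sites carries a proportion $1-o(1)$ of $\omega_K$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{ALV} M. Akman, J. Lewis and A. Vogel. Hausdorff dimension and $\sigma$ finiteness of $p$-harmonic measures in space when $p\ge n$. \emph{Nonlinear Anal.} 129 (2015).
\bibitem{ASS} A. Asselah, B. Schapira and P. Sousi. Local times and capacity for transient branching random walks. arXiv:2303.17572.
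\bibitem{BDH} T. Bai, J.-F. Delmas and Y. Hu. Branching capacity and Brownian snake capacity. arXiv:2402.13735.
\bibitem{BE} D. Bakry and M. \'Emery. Diffusions hypercontractives. \emph{S\'eminaire de Probabilit\'es XIX}, Springer, 1985.
\bibitem{BMa} C. Bandle and M. Marcus. ``Large'' solutions of semilinear elliptic equations: existence, uniqueness and asymptotic behaviour. \emph{J. Anal. Math.} 58 (1992).
\bibitem{BM} E. Bolthausen and K. M\"unch-Berndl. Quantitative estimates of discrete harmonic measures. \emph{Israel J. Math.} 124 (2001).
\bibitem{Bou} J. Bourgain. On the Hausdorff dimension of harmonic measure in higher dimension. \emph{Invent. Math.} 87 (1987).
\bibitem{CS} M. J. Colbrook and S. Sadeghi. A dimension-independent gap for harmonic measure. arXiv:2612.11001.
\bibitem{DLG} J.-S. Dhersin and J.-F. Le Gall. Wiener's test for super-Brownian motion and the Brownian snake. \emph{Probab. Theory Related Fields} 108 (1997).
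\bibitem{HSC} W. Hebisch and L. Saloff-Coste. Gaussian estimates for Markov chains and random walks on groups. \emph{Ann. Probab.} 21 (1993).
\bibitem{JW} P. W. Jones and T. H. Wolff. Hausdorff dimension of harmonic measures in the plane. \emph{Acta Math.} 161 (1988).
\bibitem{JM} A. J\"ungel and D. Matthes. An algorithmic construction of entropies in higher-order nonlinear PDEs. \emph{Nonlinearity} 19 (2006).
\bibitem{LS} S. P. Lalley and Y. Shao. On the maximal displacement of critical branching random walk. \emph{Probab. Theory Related Fields} 162 (2015).
\bibitem{Law} G. F. Lawler. A discrete analogue of a theorem of Makarov. \emph{Combin. Probab. Comput.} 2 (1993).
\bibitem{LG94} J.-F. Le Gall. Hitting probabilities and potential theory for the Brownian path-valued process. \emph{Ann. Inst. Fourier} 44 (1994), 277--306.
\bibitem{LG99} J.-F. Le Gall. \emph{Spatial branching processes, random snakes and partial differential equations}. Birkh\"auser, 1999.
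\bibitem{LVV} J. L. Lewis, G. C. Verchota and A. L. Vogel. Wolff snowflakes. \emph{Pacific J. Math.} 218 (2005).
\bibitem{Mak} N. G. Makarov. On the distortion of boundary sets under conformal mappings. \emph{Proc. London Math. Soc.} 51 (1985).
\bibitem{Mat} P. Mattila. \emph{Geometry of sets and measures in Euclidean spaces}. Cambridge University Press, 1995.
\bibitem{Oks} B. \O ksendal. Brownian motion and sets of harmonic measure zero. \emph{Pacific J. Math.} 95 (1981).
\bibitem{W93} T. H. Wolff. Plane harmonic measures live on sets of $\sigma$-finite length. \emph{Ark. Mat.} 31 (1993).
\bibitem{W95} T. H. Wolff. Counterexamples with harmonic gradients in $\R^3$. In \emph{Essays on Fourier analysis in honor of Elias M. Stein}, Princeton University Press, 1995.
\bibitem{Zhu} Q. Zhu. On the critical branching random walk I: Branching capacity and visiting probability. arXiv:1611.10324.
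\end{thebibliography}

\end{document}
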